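\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathcal F}
\newcommand{\1}{\mathbf1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\gc}{\gamma_c}
\newcommand{\mm}{\mathfrak m}
\newcommand{\wh}{\widehat}

\begin{document}
\title[Almost-sure Fourier asymptotics of subcritical chaos]
{Almost-sure Fourier asymptotics of subcritical Gaussian multiplicative chaos}
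\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the almost-sure size of the Fourier coefficients $C_n$ of
Gaussian multiplicative chaos on $\T^d$, for every subcritical parameter
$0<\gamma<\gc=\sqrt{2d}$ and every logarithmic covariance with smooth
remainder. This answers a question of Garban and Vargas. Let $2\delta$
be the Fourier dimension. For $\gamma<\gc/2$, the sequence
$|n|^\delta|C_n|$ has envelope of order $(\log|n|)^{1/2}$; we prove an
exact test for its upper and lower classes and a Gumbel limit for its
maximum. For $\gamma=\gc/2$, its maximum over $|n|\le N$, divided by
$(\log N)^{1/4}$, converges almost surely to the square root of an
explicit critical-chaos integral. For $\gamma>\gc/2$, with
$\alpha=\gc/\gamma$ and $H$ nondecreasing, the limsup of
$|n|^\delta|C_n|(\sqrt{\log|n|}/H(\log\log|n|))^{1/\alpha}$ vanishes if
$1/H$ is integrable at infinity and is infinite otherwise. In particular,
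the Fourier dimension is attained exactly when $\gamma>\gc/2$. The main
tool is a concentration estimate for the maximum over a frequency annulus,
in which each local piece of noise is charged only for the frequencies
that it can resolve.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Subcritical Fourier envelopes}
Gaussian multiplicative chaos (GMC) is the random measure that Kahane
\cite{Kahane} obtained by exponentiating a log-correlated field. Although
singular, it has polynomially decaying Fourier coefficients throughout
the subcritical range, and the exponent is known \cite{LQT,OV}. The first
open problem listed by Garban and Vargas \cite{GV} asks for more, namely
the optimal almost-sure asymptotics of the coefficients. Cai, Chen, Fang
and Guo \cite{CCFG} solved it on the circle at the critical parameter.
We solve it for all subcritical parameters, in all dimensions.

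Let $\T^d=(\R/2\pi\Z)^d$ and $\gc=\sqrt{2d}$. A real symmetric positive
semidefinite kernel $K$ on $\T^d$ is \emph{admissible} if it is smooth off
the diagonal and, near the diagonal,
\[
 K(x,y)=-\log|x-y|+g(x,y)\qquad\text{with $g$ smooth}.
\]
Examples are the circle kernel $-\log|e^{\ii x}-e^{\ii y}|$, for which
$g(x,x)=0$, and the covariance of the Gaussian free field on $\T^2$.
Let $X^K$ be a centered Gaussian field with covariance $K$, and let
$X^K_\varepsilon$ be a standard mollification. For $0<\gamma<\gc$ put
\begin{equation}\label{eq:chaos}
 M_\gamma(\mathrm dx)=\lim_{\varepsilon\downarrow0}
 e^{\gamma X^K_\varepsilon(x)-\frac{\gamma^2}2\E X^K_\varepsilon(x)^2}\dd x,
\end{equation}
a weak limit in probability. The critical measure $M_{\gc}$ is defined
by the same formula with the extra factor $\sqrt{\log(1/\varepsilon)}$.
Fix $\gamma\in(0,\gc)$ and set
\[
 C_n=\int_{\T^d}e^{\ii n\cdot x}M_\gamma(\mathrm dx),\qquad
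 \alpha=\frac{\gc}{\gamma},\qquad
 \delta=\begin{cases}(d-\gamma^2)/2,&\gamma\le\gc/2,\\
 (\gc-\gamma)^2/2,&\gamma\ge\gc/2.\end{cases}
\]
The Fourier dimension of $M_\gamma$ is $2\delta$. For $\gamma\le\gc/2$
define the positive finite random variable
\begin{equation}\label{eq:V}
 V=\kappa\int_{\T^d}e^{\gamma^2g(x,x)}M_{2\gamma}(\mathrm dx),\qquad
 \kappa=2^{d-\gamma^2}\pi^{d/2}\,
 \frac{\Gamma((d-\gamma^2)/2)}{\Gamma(\gamma^2/2)} .
\end{equation}

\subsection{Main results}
In the three theorems, $d\ge1$ and the admissible kernel $K$ are arbitrary.

\begin{mainthm}[Gaussian phase]\label{thm:A}
Let $0<\gamma<\gc/2$.
\begin{enumerate}
\item[(i)] For every nondecreasing $h:[1,\infty)\to\R$, almost surely
\[
 \limsup_{|n|\to\infty}\Bigl(\frac{|n|^{2\delta}|C_n|^2}{V}-h(|n|)\Bigr)
 =\begin{cases}-\infty,&\sum_{n\ne0}e^{-h(|n|)}<\infty,\\
 +\infty,&\sum_{n\ne0}e^{-h(|n|)}=\infty.\end{cases}
\]
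\item[(ii)] Let $v_d$ be the volume of the unit ball. As $N\to\infty$,
\[
 \max_{|n|\le N}\frac{|n|^{2\delta}|C_n|^2}{V}-\log\frac{v_dN^d}{2}
\]
converges stably relative to $\sigma(X^K)$ to a variable independent of
$X^K$ with distribution function $\exp(-e^{-x})$.
\end{enumerate}
\end{mainthm}

In particular $\limsup|n|^\delta|C_n|/\sqrt{\log|n|}=\sqrt{dV}$ almost
surely, and more precisely
\[
 \limsup_{|n|\to\infty}
 \frac{V^{-1}|n|^{2\delta}|C_n|^2-d\log|n|-\log\log|n|}{\log\log\log|n|}=1 .
\]

\begin{mainthm}[Freezing threshold]\label{thm:B}
Let $\gamma=\gc/2$. Almost surely,
\[
 \limsup_{|n|\to\infty}\frac{|n|^{d/4}|C_n|}{(\log|n|)^{1/4}}
 =\lim_{N\to\infty}\frac{\max_{|n|\le N}|n|^{d/4}|C_n|}{(\log N)^{1/4}}
 =\sqrt{dV}.
\]
\end{mainthm}

For the circle kernel this limit is $(2\pi)^{1/4}M_{\sqrt2}(\T)^{1/2}$.

\begin{mainthm}[Frozen phase]\label{thm:C}
Let $\gc/2<\gamma<\gc$, let $H:[1,\infty)\to(0,\infty)$ be nondecreasing,
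and put
\[
 \Omega_H(N)=N^\delta\Bigl(\frac{\sqrt{\log N}}{H(\log\log N)}\Bigr)^{1/\alpha}.
\]
Almost surely,
\[
 \limsup_{|n|\to\infty}\Omega_H(|n|)\,|C_n|
 =\begin{cases}0,&\int_1^\infty\dd x/H(x)<\infty,\\
 \infty,&\int_1^\infty\dd x/H(x)=\infty.\end{cases}
\]
The quantity $\limsup_{N\to\infty}\Omega_H(N)\sup_xM_\gamma(B(x,1/N))$
obeys the same dichotomy.
\end{mainthm}

Thus in the frozen phase the Fourier decay is as fast as the heaviest
balls allow, at the precision of an integral test. The exponent of the
logarithmic correction equals $1/2$, $1/4$ and $-\gamma/(2\gc)$ in the
three regimes, so it jumps on both sides of $\gc/2$. Taking $H(x)=x^2$ in
Theorem~\ref{thm:C}, we also obtain the following consequence of the
three theorems.

\begin{corollary}\label{cor:end}
Almost surely, $|n|^\delta C_n\to0$ if $\gamma>\gc/2$, and
$\sup_n|n|^\delta|C_n|=\infty$ if $\gamma\le\gc/2$.
\end{corollary}

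The exceptional null sets may depend on $\gamma$, $K$ and the
deterministic gauge $h$ or $H$.

\subsection{Relation to earlier work}
Garban and Vargas \cite{GV} showed on the circle that $C_n\to0$, and that
$n^\delta C_n$ has a Gaussian-mixture limit when $\gamma<1/\sqrt2$. The
Fourier dimension was found by Lin, Qiu and Tan \cite{LQT} in dimension
one, and by Orsoni and Verreault \cite{OV} for all admissible kernels on
tori. These results determine the envelope up to a factor $|n|^{o(1)}$.
The optimal logarithmic correction is raised as a question in
\cite[Section 1.5]{OV}.

The sharpest subcritical bound known to us is due to Guo
\cite[Theorem 1.4]{Guo}, who also treats complex parameters. For real
$\gamma\in(1/\sqrt2,\sqrt2)$ on the circle it gives
\[
 |C_n|\le|n|^{-\delta}(\log|n|)^{1-3/(2\alpha)+o(1)},
\]
so that the Fourier dimension is attained when $\gamma>2\sqrt2/3$.
Theorem~\ref{thm:C} gains the factor $(\log|n|)^{1-1/\alpha}$ and proves
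the matching lower bound. At criticality, Wong \cite{Wong} obtained
almost-sure decay $(\log|n|)^{-1/2+o(1)}$, and
\cite[Theorem B]{CCFG} gives an integral test on the circle. That test is
the statement obtained by setting $d=\alpha=1$ and $\delta=0$ in the Fourier
assertion of Theorem~\ref{thm:C}. We neither use it nor reprove it.

Garban and Vargas also asked for the GMC analogue of the almost-sure
estimates of Harper \cite{Harper} and Caich \cite{Caich} for random
multiplicative functions, a model that corresponds to $\gamma=\gc/2$.
Theorem~\ref{thm:B} is this analogue, with the exact constant. A law of
similar form is conjectured in the arithmetic setting by Verreault
\cite{Ver}.

The test in Theorem~\ref{thm:C} reflects Hu's test \cite{Hu} for the
minimum of a branching random walk. The energy exponent in
Lemma~\ref{lem:moments} goes back to Hu and Shi \cite{HS}; see \cite{LRV}
for related estimates for GMC. Logarithmic refinements of the modulus of
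continuity of cascades appear in \cite{BKNSW}.

We borrow several techniques. Comparison with a finite-range field through
smooth perturbations is used in \cite{OV,CCFG}; see also \cite{JSW}.
From \cite{CCFG} we adapt the approximation of the comparison multiplier
by an adapted one (Section 8.4 there), the killed critical martingale
(Section 3.2; compare \cite{LacCrit}), and the counting of excursions by
Fatou's lemma (Section 7.3). Brackets in the scale parameter are a basic
tool in \cite{LacIII}. Our Gaussian approximation follows the
interpolation method of \cite{CCK,Rollin}, and is followed by a planar
form of Berman's comparison inequality \cite{Berman}.

\subsection{Proof strategy}
Reveal the field scale by scale, and let $S_t$ be the maximum of
$|n|^\delta|C_n|$ over $|n|\asymp e^t$. Each coefficient is a martingale
whose bracket is governed by an energy $Q_s$ at times $s$ near $t$.
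A union bound gives roughly $S_t\lesssim\sqrt{tQ_t}$. For
$\gamma\ge\gc/2$ this is wasteful at the exceptional times when $Q_t$ is
large. The excess energy then sits in a small ball, of radius $e^{-s}$
say, whose Fourier transform distinguishes only about $e^{d(t-s)}$ of
the $e^{dt}$ frequencies.

Proposition~\ref{prop:conc} takes this into account at all scales at once.
We apply the Clark--Ocone formula to $S_t$ itself. The derivative with
respect to noise at time $s$ is bounded by a localized and rescaled
maximum of the type $S_{t-s}$. Therefore $\E[S_t\mid\F_s]$ has bracket
density at most $C\mm(t-s)^2Q_s$, where $\mm$ bounds the \emph{first
moment} of such maxima. The union bound is then needed only in
expectation. In the frozen phase $\mm$ decays polynomially, and
$\sup_{t\ge T}S_t$ inherits the tail of $(\int_{T/2}^\infty Q_s\dd s)^{1/2}$.
An explicit supermartingale bounds this tail without logarithmic loss.

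At the threshold, the same proposition replaces $S_t$ by its conditional
mean at a time in the sparse grid $\{i^{5/2}\}$, along which
Seneta--Heyde convergence holds almost surely. Conditional Gaussian
approximation then identifies the constant. Below the threshold that
approximation has exponentially small errors, which is enough for
Theorem~\ref{thm:A}.

\subsection{Organization}
Section~\ref{sec:model} introduces the auxiliary field and the coupling.
Section~\ref{sec:energy} contains the energy and barrier estimates,
Section~\ref{sec:conc} the concentration estimate, and
Section~\ref{sec:gauss} the Gaussian approximation.
Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in
Sections~\ref{sec:A}, \ref{sec:B} and \ref{sec:C}. Supporting proofs are
in Appendices~\ref{app:killed} and \ref{app:interp}.

\section{The auxiliary field and the coupling}\label{sec:model}
The letters $C,c$ denote positive deterministic constants, which may depend
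on $d$, $\gamma$, and fixed kernels, exponents and test functions.
In almost-sure statements, constants implied by $O(\cdot)$ may be random.
We identify densities with measures and write
$\wh\varsigma(\xi)=\int e^{\ii\xi\cdot x}\varsigma(\mathrm dx)$.

\subsection{Auxiliary field and measures}
Fix a nonnegative, radial, radially nonincreasing
$\phi\in C_c^\infty(B(0,1/2))$ with $\|\phi\|_2=1$. Put $k=\phi*\phi$
and $\phi_{s,y}(x)=\phi(e^s(x-y))$. With $\Xi$ a white noise on
$\T^d\times[0,\infty)$, let
\[
 X_t(x)=\int_0^t\!\!\int_{\T^d}e^{sd/2}\phi_{s,y}(x)\,\Xi(\mathrm dy\dd s).
\]
This field is smooth in $x$, with covariance $\int_0^tk(e^s(x-y))\dd s$.
Its limit $X_\infty$ has the admissible covariance
\begin{equation}\label{eq:Kstar}
 K_*(z)=\int_0^\infty k(e^sz)\dd s
 =-\log|z|+g_*-\int_0^1\frac{k(vz)-1}{v}\dd v\qquad(0<|z|\le1),
\end{equation}
for a constant $g_*$, and $K_*(z)=0$ for $|z|\ge1$. The usual filtration
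$(\F_s)$ is generated by $\Xi$ and by the independent smooth fields of
Lemma~\ref{lem:coupling}, which we include in $\F_0$.

The increments after time $r$ are independent of $\F_r$, and are
independent on sets at distance at least $e^{-r}$. They also have the
following \emph{scaling property}. If $\tau$ is a finite stopping time and
$y$ is $\F_\tau$-measurable, then
$((X_{\tau+s}-X_\tau)(y+e^{-\tau}v))_{s\ge0,|v|\le1}$ is independent of
$\F_\tau$ and has the law of $(X_s(v))_{s\ge0,|v|\le1}$. For deterministic
$(\tau,y)$ one compares covariances, and the general case follows by
discretization. Put
\begin{gather*}
 \mu_s=e^{\gamma X_s-\gamma^2s/2},\qquad \mu_{r,s}=\mu_s/\mu_r,\qquad
 \nu_s=e^{2\gamma X_s-2\gamma^2s}=e^{-\gamma^2s}\mu_s^2,\\
 R_s=\gc s-X_s,\qquad w_s=e^{\gc X_s-sd}=e^{sd-\gc R_s},\qquad
 W_s(\psi)=\int\psi w_s\dd x .
\end{gather*}

\begin{theorem}[\cite{Kahane,Ber,DRSV,SH,JS}; see \cite{LacCrit}]\label{thm:import}
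\leavevmode
\begin{enumerate}
\item[(i)] The measures $\mu_s$ converge weakly almost surely, and in $L^1$
against bounded functions, to a measure $\mu$ of full support. It is the
chaos \eqref{eq:chaos} of $X_\infty$.
\item[(ii)] The signed measures $R_sw_s\dd x$ converge weakly almost surely
to a finite positive measure $D$ of full support, and $\sqrt{2/\pi}\,D$ is
the critical chaos of $X_\infty$.
\end{enumerate}
\end{theorem}

These statements are local, so they pass from $\R^d$ to the torus. We write
$\nu=\lim\nu_s$ if $\gamma<\gc/2$, and $\nu=\sqrt{2/\pi}\,D$ if
$\gamma=\gc/2$. Set $\kappa_*=\kappa e^{\gamma^2g_*}$.

\subsection{Comparison with an admissible field}
The main theorems depend only on the law of $X^K$, so we may choose its
realization.

\begin{lemma}\label{lem:coupling}
There are a realization of $X^K$ and a strictly positive smooth random
function $f$ such that $M_\gamma=f\mu$ and, for $\gamma\le\gc/2$,
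$V=\kappa_*\nu(f^2)$. There are also strictly positive smooth
$\F_s$-measurable functions $f_s$ such that
$\|f-f_s\|_{C^{2d}}=O(e^{-s/4})$ almost surely along each fixed arithmetic
progression.
\end{lemma}
\begin{proof}
The kernel $\Delta=K-K_*$ is smooth. Let $(\Delta_{jl})$ be its matrix in
the Fourier basis, and let $\mathsf C$ be the stationary kernel with
eigenvalues $\sum_l|\Delta_{jl}|$. It is real and smooth, and
$\mathsf C+\Delta\ge0$ by diagonal dominance. Let $Y_+$ be an independent
smooth field with covariance $\mathsf C+\Delta$. Then $X^+=X_\infty+Y_+$ has
covariance $\mathsf K=K+\mathsf C\ge K_*$.

The eigenvalues of $K_*$ are
$\int_0^\infty e^{-sd}\wh\phi(e^{-s}j)^2\dd s\asymp(1+|j|)^{-d}$.
By the Lax--Milgram theorem, $\mathsf K:H^{-d/2}\to H^{d/2}$ is invertible.
Since $\mathsf K-K_*$ is smoothing, $\mathsf K^{-1}$ is bounded from $H^d$ to
$L^2$. Hence $x\mapsto\mathsf h_x=\mathsf K^{-1}\mathsf C(x,\cdot)$ is
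smooth with values in $L^2$. As $\mathsf K\ge\mathsf C$, the smooth kernel
$\mathsf C-\mathsf C\mathsf K^{-1}\mathsf C$ is the covariance of a further
independent smooth field $Y_0$. The field
$Y_-(x)=\langle X^+,\mathsf h_x\rangle+Y_0(x)$ has covariance $\mathsf C$,
and its cross-covariance with $X^+$ is also $\mathsf C$. Thus
$X^K:=X^+-Y_-$ has covariance $K$, and $Y=X^K-X_\infty$ is smooth.

Under mollification, $Y_\varepsilon\to Y$ uniformly, and the difference of
the two variances tends uniformly to $\Delta(x,x)=g(x,x)-g_*$. So
$M_\gamma=f\mu$ with $f=\exp(\gamma Y-\gamma^2\Delta(x,x)/2)$. In the same
way $M_{2\gamma}=e^{-\gamma^2\Delta(x,x)}f^2\nu$, which gives the formula
for $V$.

Finally, $Y(x)+\langle X_\infty,\mathsf h_x\rangle$ is $\F_0$-measurable.
Define $f_s$ by replacing $\langle X_\infty,\mathsf h_x\rangle$ with
$\langle X_s,\mathsf h_x\rangle$. The covariance operator of $X_\infty-X_s$
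has norm at most $Ce^{-sd}$ on $L^2$. Every Sobolev norm of
$x\mapsto\langle X_\infty-X_s,\mathsf h_x\rangle$ therefore has second moment
at most a constant times $e^{-s}$. Sobolev embedding and Borel--Cantelli
finish the proof.
\end{proof}

For a finite complex measure $\varsigma$, a smooth function $\psi$ and
$n\ne0$, Fourier convolution gives
\begin{equation}\label{eq:mult}
 |\wh{\psi\varsigma}(n)|\le C\|\psi\|_{C^{2d}}
 \Bigl(\max_{|n|/2\le|m|\le2|n|}|\wh\varsigma(m)|
 +|n|^{-d}\|\varsigma\|_{\rm TV}\Bigr).
\end{equation}

\section{Energy and barrier estimates}\label{sec:energy}

\subsection{Scaled norms and energies}
Put $q=d+1$ and
\[
 \|F\|_{(s)}^2=e^{-sd}\sum_{j=0}^qe^{-2js}\|\nabla^jF\|_2^2 .
\]
Uniformly in $s\ge0$,
\begin{gather}
 \|F\|_\infty+e^{-s}\|\nabla F\|_\infty\le Ce^{sd}\|F\|_{(s)},\qquad
 \|\psi F\|_{(s)}\le C\|\psi\|_{(0)}\|F\|_{(s)},\label{eq:sob}\\
 |\wh{\phi_{s,y}F}(\xi)|\le\frac{C\|\phi_{s,y}F\|_{(s)}}{(1+e^{-s}|\xi|)^{q}},
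 \qquad e^{sd}\int\|\phi_{s,y}F\|_{(s)}^2\dd y\le C\|F\|_{(s)}^2 .
 \label{eq:loc}
\end{gather}
For \eqref{eq:sob}, rescale cubes of side comparable to $e^{-s}$ to unit size.
There $H^q$ is an algebra that embeds in $C^1$, and the rescaled $\psi$ has
norm at most $C(\|\psi\|_\infty+\|\nabla^q\psi\|_2)$. For \eqref{eq:loc}, use
integration by parts, Cauchy--Schwarz and Leibniz's rule.

Let $P_s=(e^{-js}\nabla^jX_s)_{1\le j\le q}$ and $J_s=(1+|P_s|^2)^q$. Define
\[
 Q_s=e^{(2\delta-d)s}\int\mu_s^2J_s\dd x,\qquad
 Q_s^{(b)}=\int w_se^{-bR_s}J_s\dd x\quad(0\le b\le\gc).
\]
Then $Q_s=\int\nu_sJ_s\dd x$ if $\gamma\le\gc/2$, and
$Q_s=Q_s^{(2\gamma-\gc)}$ if $\gamma\ge\gc/2$. The chain rule, together with
\eqref{eq:sob} for $F=e^{-(\gc+b)R_s/2}$, gives
\begin{equation}\label{eq:energy}
 e^{2\delta s}\|\mu_s\|_{(s)}^2\le CQ_s,\qquad
 \max_xe^{-(\gc+b)R_s(x)}\le CQ_s^{(b)} .
\end{equation}

Fix $x$. The block $P^j$ of $P(x)$ solves
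$\mathrm dP^j_s=-jP^j_s\dd s+\mathrm d\mathsf B^j_s$, where
$(X_s(x),\mathsf B_s)$ is a Brownian motion with a constant covariance
matrix. Let $\widetilde\E$ denote expectation after tilting by the martingale
$w_s(x)$, or by $\nu_s(x)$. Either tilt adds a constant drift to this
Brownian motion. Under the tilt by $w$, the process $R_s(x)$ is a standard
Brownian motion. For $u\ge s$, the vector $(P_u^j-e^{-j(u-s)}P_s^j)_j$ is
Gaussian, independent of $\F_s$, with bounded mean and covariance. Since
$(1+\theta|P|^2)^q\le1+\theta(1+|P|^2)^q$ for $0\le\theta\le1$,
\begin{equation}\label{eq:J}
 \widetilde\E[J_u^p\mid\F_s]^{1/p}\le C_p(1+e^{-2(u-s)}J_s)\qquad(p\ge1).
\end{equation}
In particular $\E[Q_u\mid\F_s]\le CQ_s$ for $s\le u\le s+1$.
Also $\sup_s\E Q_s^{(0)}<\infty$, and $\sup_s\E Q_s<\infty$ if
$\gamma\le\gc/2$.

\subsection{A barrier supermartingale}
Write $\tau(T,L)=\inf\{s\ge T:\min_xR_s(x)\le L\}$.

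\begin{lemma}\label{lem:barrier}
Fix $0<b\le\gc$. For $T\ge0$, $L\in\R$ and $\tau=\tau(T,L)$,
\begin{gather}
 \E\Bigl[\1_{\{T<\tau<\infty\}}Q_\tau^{(b)}+\int_T^\tau Q_s^{(b)}\dd s
 \Bigm|\F_T\Bigr]\le Ce^{-bL}Q_T^{(0)},\label{eq:super}\\
 \Prob(\tau<\infty\mid\F_T)\le Ce^{\gc L}Q_T^{(0)}.\label{eq:cross}
\end{gather}
If $\gamma>\gc/2$, then for all $\lambda>0$,
\begin{equation}\label{eq:tail}
 \Prob\Bigl(\int_T^\infty Q_s\dd s>\lambda^2\Bigm|\F_T\Bigr)
 \le C\lambda^{-\alpha}Q_T^{(0)} .
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the generator of $(z,P)=(R_s(x)-L,P_s(x))$ under the tilt
by $w$. The linear drift of $P$ contributes at most $-2qJ+2qJ^{1-1/q}$ to
$\mathcal GJ$. All other coefficients of $\mathcal G$ are constant, and the
first two derivatives of $J$ are bounded by $CJ^{1-1/(2q)}$. Since
$2q-b^2/2>1$,
\[
 \mathcal G(e^{-bz}J)\le e^{-bz}\bigl\{(b^2/2-2q)J+CJ^{1-1/(2q)}\bigr\}
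 \le e^{-bz}(C_0-J).
\]
Take $\epsilon=\min\{1,b^2/(2C_0)\}$ and
$\Phi(z,P)=2-e^{-bz}+\epsilon e^{-bz}J$. Then
$\mathcal G\Phi\le-\epsilon e^{-bz}J$. Put
$\Psi_s=\int w_s\Phi(R_s-L,P_s)\dd x$. By It\^o's formula,
\[
 \Psi_s+\epsilon e^{bL}\int_T^sQ_v^{(b)}\dd v,\qquad s\ge T,
\]
is a supermartingale; all integrands have finite moments on bounded time
intervals. On $\{\tau>T\}$ we have $R_s\ge L$ everywhere for $T\le s\le\tau$.
Hence $\Psi_s\ge\epsilon e^{bL}Q_s^{(b)}$ on that interval, and
$\Psi_T\le3Q_T^{(0)}$. Optional stopping and Fatou's lemma give
\eqref{eq:super}.

By \eqref{eq:energy}, $Q_\tau^{(b)}\ge ce^{-(\gc+b)L}$ on $\{\tau<\infty\}$, and
$e^{\gc L}Q_T^{(0)}\ge c$ on $\{\tau=T\}$. This proves \eqref{eq:cross}.
For \eqref{eq:tail}, take $b=2\gamma-\gc$ and $e^{-\gamma L}=\lambda$.
By \eqref{eq:cross}, \eqref{eq:super} and Markov's inequality, the
probability is at most
$C(e^{\gc L}+\lambda^{-2}e^{-bL})Q_T^{(0)}=2C\lambda^{-\alpha}Q_T^{(0)}$.
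\end{proof}

For integers $\beta\ge0$ put $\tau_\beta=\tau(0,-\beta)$ and
$E_\beta=\{\tau_\beta=\infty\}$. By \eqref{eq:cross},
$\Prob(E_\beta^c)\le Ce^{-\gc\beta}$. It therefore suffices to prove an
almost-sure statement on each $E_\beta$.

\begin{lemma}\label{lem:moments}
Let $\beta,s\ge1$ and $0<\eta<1$.
\begin{enumerate}
\item[(i)] $\E[Q_s^{(0)};\tau_\beta>s]\le C\beta s^{-1/2}$. Almost surely,
$W_s(1)=O(s^{-1/2+\eta})$ as $s\to\infty$.
\item[(ii)] For Borel $\varphi:[0,\infty)\to[0,1]$,
\[
 \E\Bigl[\int\varphi(R_s+\beta)w_sJ_s\dd x;\ \tau_\beta>s\Bigr]
 \le C_\eta\Bigl(\beta s^{-3/2}\int_0^\infty z\varphi(z)\dd z\Bigr)^{1-\eta}.
\]
\item[(iii)] $\E Q_s^{1/2}\le Cs^{-a}$, where $a=0$ if $\gamma<\gc/2$,
$a=1/4$ if $\gamma=\gc/2$, and $a$ is any fixed number smaller than
$3/(2\alpha)$ if $\gamma>\gc/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), tilt by $w_s(x)$, keep only the condition that $R(x)>-\beta$ on
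$[0,s/2]$, and apply \eqref{eq:J} between $s/2$ and $s$. The maximal
inequality for the martingale $W(1)$ then gives
$\Prob(\tau_\beta>T,\ \sup_{s\ge T}W_s(1)>T^{-1/2+\eta})\le C\beta T^{-\eta}$,
which is summable over dyadic $T$. For (ii), tilt and remove $J_s$ by
H\"older's inequality. Then use that Brownian motion started at $\beta$ and
killed at zero has density at most $C\beta zs^{-3/2}$ at time $s$.

Part (iii) is known for $\gamma<\gc/2$. Otherwise let $0\le b\le2\gamma-\gc$ and
$\theta=\gamma/(\gc+b)<1$. By \eqref{eq:energy},
\[
 Q_s\le Q_s^{(b)}\max_xe^{-(2\gamma-\gc-b)R_s}\le C(Q_s^{(b)})^{2\theta}.
\]
Split according to the events $E_\beta\setminus E_{\beta-1}$ and use
H\"older's inequality:
\[
 \E Q_s^{1/2}\le C\sum_{\beta\ge1}e^{-\gc\beta(1-\theta)}
 \,\E[Q_s^{(b)};\tau_\beta>s]^\theta .
\]
If $\gamma=\gc/2$, then $b=0$ and $\theta=1/2$, and (i) applies. If
$\gamma>\gc/2$, take $b>0$. By (ii) the last expectation is at most
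$C\beta e^{b\beta}s^{-3(1-\eta)/2}$. The series converges because
$b\theta-\gc(1-\theta)=\gamma-\gc<0$. Finally $3\theta(1-\eta)/2\to3/(2\alpha)$
as $b,\eta\downarrow0$.
\end{proof}

We keep the notation $a$. In the frozen phase $\alpha<2$, so we can and do fix
\begin{equation}\label{eq:a}
 \frac12+\frac1{2\alpha}<a<\frac3{2\alpha}.
\end{equation}

\subsection{The critical mass along a sparse grid}
Put $s_i=i^{5/2}$.

\begin{lemma}\label{lem:SH}
Let $\psi$ be smooth and deterministic. Almost surely, as $U\to\infty$ along
$(s_i)$,
\[
 \sqrt U\,W_U(\psi)\to\sqrt{2/\pi}\,D(\psi),\qquad
 \max_{\exp(2U^{9/10})\le|l|\le\exp(2U)}\sqrt U\,|\wh{\psi w_U}(l)|\to0 .
\]
\end{lemma}

\begin{lemma}\label{lem:hit}
Let $T_j=32^j$ and let $L_j\ge0$ be deterministic. Almost surely, for all
large $j$,
\[
 \Prob(\tau(T_j,L_j)\le T_{j+1}\mid\F_{T_j})
 \ge c\min\{1,\ D(1)\,e^{\gc L_j}T_j^{-1/2}\}.
\]
\end{lemma}

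Both lemmas are proved in Appendix~\ref{app:killed}.

\section{Concentration of annular maxima}\label{sec:conc}
Let $\A_t=\{n\in\Z^d:e^t\le|n|<e^{t+1}\}$, and put
\[
 \mm(t)=e^{\delta t}\quad(t\le0),\qquad \mm(t)=(1+t)^{1/2-a}\quad(t\ge0).
\]
For a complex martingale, $\langle N\rangle$ means $\langle N,\overline N\rangle$.

\subsection{First moments}
\begin{lemma}\label{lem:max}
Let $p\ge2$. Let $(N^\theta)$ be a measurable family of continuous local
martingales starting at zero, indexed by a $\sigma$-finite measure space.
Suppose that $\|\langle N^\theta\rangle_s^{1/2}\|_{L^p(\mathrm d\theta)}\le A_s^{1/2}$
for all $s$, where $A$ is continuous, adapted and increasing, with $A_0=0$.
Then $N^*=\|\sup_s|N_s^\theta|\|_{L^p(\mathrm d\theta)}$ satisfies, with $C$
universal,
\[
 \Prob(N^*>C\sqrt p\,\lambda)\le2\,\E\min\{1,(A_\infty/\lambda^2)^{p/2}\},
 \qquad \E N^*\le4C\sqrt p\,\E A_\infty^{1/2}.
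\]
\end{lemma}
\begin{proof}
Stop when $A$ reaches $\lambda^2$. The Burkholder--Davis--Gundy inequality
holds in $L^p$ with constant $C\sqrt p$ \cite{BY}, so the stopped family has
$\E(N^*)^p\le(C\sqrt p)^p\,\E(A_\infty\wedge\lambda^2)^{p/2}$. Apply Markov's
inequality and add $\Prob(A_\infty\ge\lambda^2)$. Integration in $\lambda$
gives the second bound.
\end{proof}

Suppose that at most $e^{Ct}$ martingales, $t\ge2$, all have brackets
bounded by $A$. Taking the uniform probability measure and $p=t$, we see that
their maximum has mean at most $C'\sqrt t\,\E A_\infty^{1/2}$.

Let $F$ be smooth and $\F_r$-measurable. The martingale
$N_s=\wh{F\mu_{r,s}}(\xi)$, $s\ge r$, has integrand
$\gamma e^{sd/2}(\phi_{s,y}F\mu_{r,s})^{\wedge}(\xi)$ with respect to $\Xi$.
By \eqref{eq:loc},
\begin{equation}\label{eq:br0}
 \mathrm d\langle N\rangle_s\le C(1+e^{-s}|\xi|)^{-2q}\|F\mu_{r,s}\|_{(s)}^2\dd s .
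\end{equation}
Here $\xi\in\Z^d$, or $\xi\in\R^d$ if $F$ is supported in the unit ball.
Since $q\ge2\delta$, for $|\xi|\asymp e^t$ this gives
\begin{equation}\label{eq:br}
 e^{2\delta t}\dd\langle N\rangle_s
 \le Ce^{-2\delta|t-s|}\,e^{2\delta s}\|F\mu_{r,s}\|_{(s)}^2\dd s .
\end{equation}

\begin{lemma}\label{lem:first}
Let $\psi$ be smooth and deterministic, $t\ge2$ and $0\le r\le t\le u$. Then
\begin{gather}
 \E\max_{n\in\A_t}\sup_s|n|^\delta|\wh{\psi\mu_s}(n)|\le C\mm(t),\label{eq:first}\\
 \E\max_{n\in\A_t}|n|^\delta
 \bigl(|\wh{\psi\mu_r}(n)|+|\wh{\psi\mu}(n)-\wh{\psi\mu_u}(n)|\bigr)
 \le C\sqrt t\,(e^{-\delta(t-r)}+e^{-\delta(u-t)}),\label{eq:outer}\\
 \sup_{n\in\Z^d}\E|\wh\mu(n)-\wh{\mu_u}(n)|\le Ce^{-\delta u}.\label{eq:rate}
\end{gather}
For all $t\in\R$, $u\ge0$ and deterministic $F\in C_c^\infty(B(0,1))$,
\begin{equation}\label{eq:local}
 \E\sup_{\xi\in\R^d,\ e^t\le|\xi|\le e^{t+1}}|\xi|^\delta|\wh{F\mu_u}(\xi)|
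 \le C\mm(t)\|F\|_{(0)},
\end{equation}
with $C$ independent of $F$.
\end{lemma}
\begin{proof}
By \eqref{eq:sob} and \eqref{eq:energy},
$e^{2\delta s}\|\psi\mu_s\|_{(s)}^2\le C\|\psi\|_{(0)}^2Q_s$. Conditional Jensen
gives $\E(\int_j^{j+1}Q_s\dd s)^{1/2}\le C\,\E Q_j^{1/2}$. Hence, for each
interval $I\subset[0,\infty)$,
\[
 \E\Bigl(\int_Ie^{-2\delta|t-s|}Q_s\dd s\Bigr)^{1/2}
 \le C\sum_{j\ge0:\ [j,j+1]\cap I\ne\emptyset}e^{-\delta|t-j|}(1+j)^{-a}.
\]
The initial values satisfy $|n|^\delta|\wh\psi(n)|\le Ce^{-\delta t}\|\psi\|_{(0)}$.
Now \eqref{eq:br} and Lemma~\ref{lem:max} give \eqref{eq:first} and
\eqref{eq:outer}. For \eqref{eq:rate}, use \eqref{eq:br0} and the last display
with $t=0$.

If $t$ is less than a fixed constant, \eqref{eq:local} follows from
$\E\int|F|\mu_u\dd x=\|F\|_1$. For large $t$, cover the annulus by at most
$Ce^{td}$ unit cubes on which $|\xi|\asymp e^t$. On each cube, Morrey's
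inequality bounds the supremum by the $W^{1,p}$ norm, uniformly in $p\ge d+1$.
The gradient of $\wh{F\mu_u}$ is the transform of $\ii xF\mu_u$. It remains to
apply Lemma~\ref{lem:max} to $F$ and to the components of $xF$, with $p=t$ and
Lebesgue measure on the union of the cubes.
\end{proof}

\subsection{The bracket of the maximum}
For a smooth deterministic $\psi$ put
\[
 S_t=S_t(\psi)=\max_{n\in\A_t}|n|^\delta|\wh{\psi\mu}(n)| .
\]

\begin{proposition}\label{prop:conc}
The martingale $s\mapsto\E[S_t\mid\F_s]$ is continuous, starts at $\E S_t$,
and satisfies
\[
 \mathrm d\bigl\langle\E[S_t\mid\F_\cdot]\bigr\rangle_s\le C\,\mm(t-s)^2Q_s\dd s ,
\]
with $C$ independent of $t\ge2$.
\end{proposition}
\begin{proof}
Let $S_t^u$ be the same maximum with $\mu_u$ in place of $\mu$. For $s\le u$
the Malliavin derivative with respect to $\Xi$ satisfies
$\mathrm D_{s,y}\mu_u=\gamma e^{sd/2}\phi_{s,y}\mu_u$, and it vanishes for $s>u$.
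The chain rule for moduli and finite maxima shows that
$S_t^u\in\mathbb D^{1,2}$, with
\[
 |\mathrm D_{s,y}S_t^u|\le\gamma e^{sd/2}\max_{n\in\A_t}|n|^\delta
 |\wh{F_{s,y}\mu_{s,u}}(n)|,\qquad F_{s,y}=\phi_{s,y}\psi\mu_s .
\]
The function $F(v)=e^{-sd}F_{s,y}(y+e^{-s}v)$ is $\F_s$-measurable and supported
in the unit ball, and $\|F\|_{(0)}=\|F_{s,y}\|_{(s)}$. This change of variables
turns the frequency $n$ into $e^{-s}n$. The scaling property and
\eqref{eq:local} therefore give
\[
 |\E[\mathrm D_{s,y}S_t^u\mid\F_s]|
 \le Ce^{sd/2}e^{\delta s}\,\mm(t-s)\|F_{s,y}\|_{(s)} .
\]
By the Clark--Ocone formula \cite{Nualart}, the bracket density of
$\E[S_t^u\mid\F_s]$ is the integral in $y$ of the square of the left side.
By \eqref{eq:sob}--\eqref{eq:energy} it is at most $C\mm(t-s)^2Q_s$.

As $u\to\infty$, $S_t^u\to S_t$ in $L^1$. The associated continuous
martingales converge uniformly in probability, and so do their brackets.
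The inequality passes to the limit.
\end{proof}

\section{Conditional Gaussian approximation}\label{sec:gauss}
In this section $\gamma\le\gc/2$, so $2\delta=d-\gamma^2$. Let $2\le r<u$, and
write $\E_r,\Prob_r$ for conditioning on $\F_r$. Let $F$ be real, smooth and
$\F_r$-measurable. For $2e^r\le|n|\le e^u$ put
\begin{equation}\label{eq:Z}
 Z_n=Z_n(F)=|n|^\delta\int e^{\ii n\cdot x}F(\mu_{r,u}-1)\dd x,\qquad
 \mathcal Q=e^{2\delta r}\|F\|_{(r)}^2 .
\end{equation}
Given $\F_r$, let $(G_n)$ be a centered Gaussian family whose real and
imaginary parts have the same covariances as those of $(Z_n)$.

\begin{lemma}\label{lem:cov}
Put $\varepsilon_n=e^r/|n|+(e^{-u}|n|)^{2\delta}$. For $|m|\le|n|$,
\[
 \Bigl|\E_rZ_n\overline{Z_m}
 -(|m|/|n|)^\delta\kappa_*e^{-\gamma^2r}\wh{F^2}(n-m)\Bigr|
 \le C\varepsilon_n\mathcal Q .
\]
The same holds for $\E_rZ_nZ_m$ with $n+m$ in place of $n-m$. Moreover
$|\E_rZ_n^2|\le C\varepsilon_n\mathcal Q$.
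\end{lemma}
\begin{proof}
The covariance of $\mu_{r,u}$ is
$\Upsilon(z)=\exp(\gamma^2\int_r^uk(e^sz)\dd s)-1$. Hence
\begin{equation}\label{eq:covsum}
 \E_rZ_n\overline{Z_m}=\frac{|n|^\delta|m|^\delta}{(2\pi)^d}
 \sum_{j\in\Z^d}\wh\Upsilon(n-j)\wh F(j)\overline{\wh F(j+m-n)} .
\end{equation}
Let $\Upsilon_0=e^{\gamma^2K_*}-1$ on $\R^d$. The functions $\Upsilon(z)$ and
$\Upsilon_0(e^rz)$ differ only for $|z|<e^{-u}$, and there by at most
$(e^r|z|)^{-\gamma^2}$. Thus
\[
 |\wh\Upsilon(l)-e^{-rd}\wh\Upsilon_0(e^{-r}l)|\le Ce^{-rd}e^{-2\delta(u-r)} .
\]
By \eqref{eq:Kstar}, $\Upsilon_0=|z|^{-\gamma^2}\psi_1+\psi_2$ with
$\psi_1,\psi_2\in C_c^\infty$ and $\psi_1(0)=e^{\gamma^2g_*}$. The transform of
$|z|^{-\gamma^2}$ is $\kappa|\xi|^{-2\delta}$. It follows that $\wh\Upsilon_0$
is bounded and equals $\kappa_*|\xi|^{-2\delta}+O(|\xi|^{-2\delta-1})$ for
$|\xi|\ge1$. Treating $|\zeta|\le|\xi|/2$ and $|\zeta|>|\xi|/2$ separately, and
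using $2\delta+1\le q$, we obtain
\[
 |\wh\Upsilon_0(\xi-\zeta)-\kappa_*|\xi|^{-2\delta}|
 \le C|\xi|^{-2\delta-1}(1+|\zeta|)^q\qquad(|\xi|\ge2).
\]
Insert this in \eqref{eq:covsum} with $\xi=e^{-r}n$ and $\zeta=e^{-r}j$.
Parseval's identity gives the main term. The errors are bounded by means of
\[
 \sum_j(1+e^{-r}|j|)^q|\wh F(j)||\wh F(j+m-n)|\le Ce^{rd}\|F\|_{(r)}^2 .
\]
The second assertion follows from $\overline{Z_{-m}}=Z_m$. For the last one,
$|\wh{F^2}(2n)|\le|n|^{-1}\|F\|_2\|\nabla F\|_2\le e^{\gamma^2r}\varepsilon_n\mathcal Q$.
\end{proof}

\begin{lemma}\label{lem:interp}
Put $\Theta=e^{3d(u-r)}e^{(\delta-d)r}\|F\|_\infty\mathcal Q$. Let $I$ be a set
of frequencies as in \eqref{eq:Z}, let $\lambda_n\ge\lambda>0$ be
$\F_r$-measurable, and let $0<\varepsilon<1$. Then
\[
 \Prob_r\Bigl(\max_{n\in I}\frac{|Z_n|}{\lambda_n}>1+\varepsilon\Bigr)
 \le\Prob_r\Bigl(\max_{n\in I}\frac{|G_n|}{\lambda_n}>1\Bigr)
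 +\frac{Cu^2\Theta}{(\varepsilon\lambda)^3},
\]
and the same inequality holds with $Z$ and $G$ interchanged.
\end{lemma}

See Appendix~\ref{app:interp} for the proof.

\section{The Gaussian phase}\label{sec:A}
Let $\gamma<\gc/2$ and $\epsilon=(\gc/2-\gamma)^2/(20d)\le1/40$. Let $\Z^d_+$
contain exactly one point of each pair $\pm n\ne0$. This loses nothing, since
$C_{-n}=\overline{C_n}$. For a large integer $T$ put
\[
 r=(1-\epsilon)T,\qquad u=(1+2\epsilon)T,\qquad
 \mathcal B_T=\{n\in\Z_+^d:e^T\le|n|\le e^{(1+\epsilon)T}\}.
\]
Take $F=f_r\mu_r$ in \eqref{eq:Z}, and set
\[
 V_T=\kappa_*\nu_r(f_r^2),\qquad \zeta_n=Z_n/\sqrt{V_T},\qquad
 \rho_T(l)=\wh{f_r^2\nu_r}(l)/\nu_r(f_r^2).
\]

\subsection{Exceedances in one block}
\begin{lemma}\label{lem:block}
Almost surely, $V_T\to V$, $\Theta=O(e^{-cT})$,
$\max_{n\in\mathcal B_T}\varepsilon_n\mathcal Q=O(e^{-cT})$, and
\begin{equation}\label{eq:zeta}
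 \max_{n\in\mathcal B_T}\bigl||\zeta_n|^2-V^{-1}|n|^{2\delta}|C_n|^2\bigr|\to0 .
\end{equation}
There is also a random $\rho_*<1$ such that $|\rho_T(l)|\le\rho_*$ and
$|\rho_T(l)|=O(|l|^{-c})$, uniformly in $l\ne0$ and large $T$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:first} applies also to $\nu$, whose parameter $2\gamma$ is
subcritical. By \eqref{eq:first} and Borel--Cantelli,
\begin{equation}\label{eq:crude}
 \wh\mu(n)=O(|n|^{-\delta}\log^2|n|),\qquad \sup_s|\wh{\nu_s}(l)|=O(|l|^{-c}).
\end{equation}
By \eqref{eq:rate}, $\sum_l(1+|l|)^{-2d}|\wh\nu(l)-\wh{\nu_r}(l)|=O(e^{-cT})$.
With Lemma~\ref{lem:coupling} this gives $V-V_T=O(e^{-cT})$. Next,
$C_n-|n|^{-\delta}Z_n$ is the $n$th coefficient of
\[
 (f-f_r)\mu+f_r(\mu-\mu_u+\mu_r).
\]
Apply \eqref{eq:mult} to both terms, using \eqref{eq:crude} for the first and
\eqref{eq:outer} for the second. We get $|n|^\delta C_n-Z_n=O(e^{-cT})$ and
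$|n|^\delta C_n=O(T^2)$ uniformly on $\mathcal B_T$, which proves \eqref{eq:zeta}.

Since $\E Q_r\le C$, we have $\mathcal Q=O(T^2)$. Also
$\varepsilon_n\le2e^{-cT}$ on $\mathcal B_T$. On $E_\beta$,
\[
 e^{(\delta-d)r}\|\mu_r\|_\infty
 =e^{-(\gc/2-\gamma)^2r}\max_xe^{-\gamma R_r}\le e^{\gamma\beta-20d\epsilon r}.
\]
As $3d(u-r)=9d\epsilon T$, the bound for $\Theta$ follows.

The uniform decay of $\rho_T$ follows from \eqref{eq:crude} and
\eqref{eq:mult}. For fixed $l$, $\rho_T(l)$ tends to the coefficient $\rho(l)$
of the probability measure $f^2\nu/\nu(f^2)$. If $|\rho(l)|=1$ for some
$l\ne0$, then $e^{\ii l\cdot x}$ is constant almost everywhere for this measure.
Hence $|\rho(jl)|=1$ for all $j$, contradicting the decay. This yields $\rho_*$.
\end{proof}

\begin{proposition}\label{prop:poisson}
Fix $A_0<\infty$. Almost surely, uniformly over $I\subset\mathcal B_T$ and
numbers $h_n\in[d\log|n|-A_0,\ 3d\log|n|]$,
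\[
 \Prob_r(|\zeta_n|^2\le h_n\text{ for all }n\in I)
 =\exp\Bigl(-\sum_{n\in I}e^{-h_n}\Bigr)+O(T^{-2}).
\]
\end{proposition}
\begin{proof}
We have $\sum_Ie^{-h_n}=O(T)$. Changing each $h_n$ by $O(T^{-3})$ therefore
changes the exponential by $O(T^{-2})$. By Lemma~\ref{lem:interp} with
$\varepsilon=T^{-4}$ and Lemma~\ref{lem:block}, it suffices to treat
$G_n/\sqrt{V_T}$ with thresholds perturbed in this way. By Lemma~\ref{lem:cov},
each of these planar Gaussian vectors has covariance
$\frac12\mathrm{Id}+O(e^{-cT})$. A linear map $\mathrm{Id}+O(e^{-cT})$ turns it
into a vector $G_n'$ of covariance $\frac12\mathrm{Id}$, and it suffices to
treat $(G'_n)$.

For $n\ne m$ let $\Sigma_{nm}$ be the cross-covariance matrix of $G_n',G_m'$,
and let $\rho_{nm}=2\|\Sigma_{nm}\|$ in operator norm. By Lemma~\ref{lem:cov},
\[
 \rho_{nm}\le|\rho_T(n-m)|+|\rho_T(n+m)|+O(e^{-cT}).
\]
Both $n\pm m$ are nonzero and one has norm at least $e^T$. Hence
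$\rho_{nm}\le\rho:=(1+\rho_*)/2$ for large $T$.

Let $\varphi_\theta$, $0\le\theta<1$, be the Gaussian density obtained by
multiplying all cross-covariances by $\theta$. Then
$\partial_\theta\varphi_\theta=\sum_{\{n,m\}}\nabla_n\cdot\Sigma_{nm}\nabla_m\varphi_\theta$.
Integrate over the product of the discs $\{|z_n|^2\le h_n\}$. In each term,
apply the divergence theorem in $z_n$ and $z_m$, take absolute values, and
extend the other integrations to the whole plane. The marginal density of
$(z_n,z_m)$ is at most
$C(1-\rho)^{-2}\exp(-(|z_n|^2+|z_m|^2)/(1+\rho_{nm}))$. Thus
\[
 \Bigl|\Prob_r(|G_n'|^2\le h_n,\ n\in I)-\prod_I(1-e^{-h_n})\Bigr|
 \le O(T)\sum_{n\ne m}\rho_{nm}\exp\Bigl(-\frac{h_n+h_m}{1+\rho_{nm}}\Bigr).
\]
Put $\vartheta=(1-\rho)/4$. Pairs with $\min|n\pm m|\le e^{\vartheta T}$
contribute to the sum at most
\[
 O(e^{d\vartheta T})\sum_{|m|\ge e^T}|m|^{-2d/(1+\rho)}=O(e^{-d\vartheta T}).
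\]
For the other pairs $\rho_{nm}=O(e^{-c\vartheta T})$, so they contribute
$O(e^{-c\vartheta T})(\sum_Ie^{-h_n})^2$. Finally,
$\prod_I(1-e^{-h_n})=\exp(-\sum_Ie^{-h_n})+O(e^{-cT})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
For (i) we first restrict the thresholds. If the series converges,
monotonicity gives $h(|n|)\ge d\log|n|-C$. We then put
$h_n=\min\{h(|n|),2d\log|n|\}$ for $n\in\mathcal I=\Z^d_+$, and
$\sum_{\mathcal I}e^{-h_n}<\infty$.

If the series diverges, put $h_n=\max\{h(|n|),d\log|n|\}$. The new series still
diverges. Indeed, whenever $h(|n|)\le d\log|n|$, the terms with
$|n|/2\le|m|\le|n|$ have sum at least $c$. It continues to diverge on
$\mathcal I=\{n\in\Z_+^d:h_n\le2d\log|n|\}$.

Let $T_{j+1}=\lfloor(1+\epsilon)T_j\rfloor$, with $T_0$ a large integer, and let
$r_j,u_j$ be the corresponding times. Put
$I_j=\{n\in\mathcal I:e^{T_j}\le|n|<e^{T_{j+1}}\}$. Fix $x\in\Z$, and let
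$\mathcal A_j$ be the event that $|\zeta_n|^2>h_n+x$ for some $n\in I_j$. By
Proposition~\ref{prop:poisson}, $\sum_j\Prob_{r_j}(\mathcal A_j)$ converges or
diverges almost surely together with $\sum_{\mathcal I}e^{-h_n}$. Also
$\mathcal A_j\in\F_{u_j}\subset\F_{r_{j+4}}$ for large $j$. Apply the conditional
Borel--Cantelli lemma along each residue class modulo $4$. The events
$\mathcal A_j$ occur finitely often in the convergent case and infinitely often
in the divergent case. Since $x$ is arbitrary, \eqref{eq:zeta} proves (i).

For (ii), take $T=\lceil(1+\epsilon)^{-1}\log N\rceil$,
$I=\{n\in\Z_+^d:e^T\le|n|\le N\}$ and $h_n=\log(v_dN^d/2)+x$. Then
$\sum_Ie^{-h_n}\to e^{-x}$, so the conditional probability in
Proposition~\ref{prop:poisson} tends almost surely to $\exp(-e^{-x})$. We may
multiply by a bounded $\F_s$-measurable variable, for any fixed $s$, and take
expectations. Approximation in $L^1$ extends this to bounded
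$\F_\infty$-measurable variables. By (i), the maximum of
$V^{-1}|n|^{2\delta}|C_n|^2$ over $|n|<e^T$ is at most $(d+o(1))T$, which is
eventually less than $h_n$. Now \eqref{eq:zeta} proves (ii).\qed

\section{The freezing threshold}\label{sec:B}
Let $\gamma=\gc/2$. Then $\delta=d/4$, $\nu_s=w_s$, $Q_s=Q_s^{(0)}$, and
$\mm(t)=(1+t)^{1/4}$ for $t\ge0$. Fix a strictly positive smooth deterministic
$\psi$, and put $\mathsf v=\kappa_*\nu(\psi^2)$ and $S_t=S_t(\psi)$.

\subsection{Removing the highest points}
For large $t$ put
\[
 r=t-8\log t,\quad u=t+8\log t,\quad L=\log^2t,\quad
 \Lambda_t=\int\1_{\{R_r\le L+1\}}w_rJ_r\dd x .
\]
Let $\chi:\R\to[0,1]$ be smooth, zero on $(-\infty,0]$ and one on $[1,\infty)$.
Put $F=\chi(R_r-L)\psi\mu_r$, $F'=\psi\mu_r-F$, $Z_n=Z_n(F)$ and
$Z_n'=Z_n(F')$. The chain rule gives
\[
 \mathcal Q\le CQ_r,\qquad e^{2\delta r}\|F'\|_{(r)}^2\le C\Lambda_t,\qquad
 e^{(\delta-d)r}\|F\|_\infty\le Ce^{-\gamma L}.
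\]
For $F$ and $n\in\A_t$, the errors in Section~\ref{sec:gauss} thus satisfy
\begin{equation}\label{eq:Berr}
 \varepsilon_n\mathcal Q\le Ct^{-4}Q_r,\qquad \Theta\le Ct^{-20}Q_r .
\end{equation}
By \eqref{eq:outer},
\begin{equation}\label{eq:Bout}
 \E\Bigl|S_t-\max_{\A_t}|Z_n+Z_n'|\Bigr|\le Ct^{-3/2}.
\end{equation}
For $j\le q$ we have $\E|e^{-js}\nabla^j\mu_{r,s}(x)|^2\le Ce^{\gamma^2(s-r)}$.
Leibniz's rule gives $\E_r\,e^{2\delta s}\|F'\mu_{r,s}\|_{(s)}^2\le C\Lambda_t$
for $s\ge r$. By \eqref{eq:br} and Lemma~\ref{lem:max},
\begin{equation}\label{eq:Bhigh}
 \E_r\max_{\A_t}|Z_n'|\le C\sqrt{t\Lambda_t}.
\end{equation}

\subsection{The upper bound}
\begin{proposition}\label{prop:Bup}
Almost surely, $\limsup t^{-1/4}S_t\le\sqrt{d\mathsf v}$ as $t\to\infty$ through
integers.
\end{proposition}
\begin{proof}
Let $\sigma=s_i$, where $s_{i+1}\le t<s_{i+2}$. Then
$t-\sigma\asymp r-\sigma\asymp t^{3/5}$.

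\emph{Concentration.} Put $\eta=1/100$ and
$\mathcal R_s=\int w_sJ_s\1_{\{J_s>s^\eta\}}\dd x$. By \eqref{eq:J},
$\E\int_1^\infty\mathcal R_s\dd s<\infty$. By Lemma~\ref{lem:moments}(i),
$Q_s\le s^\eta W_s(1)+\mathcal R_s\le O(s^{-1/2+2\eta})+\mathcal R_s$. Hence,
almost surely,
\[
 \int_\sigma^\infty\mm(t-s)^2Q_s\dd s
 =O\bigl(t^{9/10}t^{-1/2+2\eta}+t^{3/10}\bigr)=o(t^{0.45}).
\]
A continuous martingale moves by $t^{0.24}$ while its bracket grows by at most
$t^{0.45}$ with probability at most $2\exp(-t^{0.03}/2)$.
Proposition~\ref{prop:conc} and Borel--Cantelli give
\begin{equation}\label{eq:Bconc}
 S_t-\E_\sigma S_t=o(t^{1/4})\qquad\text{almost surely}.
\end{equation}

\emph{The conditional mean at time $r$.} By Lemma~\ref{lem:cov} and
\eqref{eq:Berr}, each $G_n$ has planar covariance at most $\frac v2\mathrm{Id}$,
where $v=\kappa_*W_r(\psi^2)+Ct^{-4}Q_r$. So
$\Prob_r(|G_n|>\lambda)\le e^{-\lambda^2/v}$ and
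$\E_r\max_{\A_t}|G_n|^2\le v(td+C)$. Integrate Lemma~\ref{lem:interp} over
$\lambda_n=\lambda$, with $\varepsilon=1/t$ and the error capped at one:
\[
 \E_r\max_{\A_t}|Z_n|\le(1+1/t)\sqrt{v(td+C)}+Ct(t^2\Theta)^{1/3}.
\]
Together with \eqref{eq:Berr}--\eqref{eq:Bhigh}, this yields
\begin{equation}\label{eq:Bmean}
 \E_rS_t\le(1+C/t)\sqrt{d\kappa_*\,tW_r(\psi^2)}+C\sqrt{t\Lambda_t}+\mathcal E_t,
\end{equation}
where $\mathcal E_t\ge0$ and $\E\mathcal E_t\le Ct^{-3/2}$.

\emph{Return to the grid.} Take $\E_\sigma$ in \eqref{eq:Bmean}. The last term
tends to zero almost surely, since its means are summable. For the first,
Jensen's inequality and Lemma~\ref{lem:SH} give
\[
 \E_\sigma\sqrt{\kappa_*W_r(\psi^2)}\le\sqrt{\kappa_*W_\sigma(\psi^2)}
 =(\sqrt{\mathsf v}+o(1))t^{-1/4}.
\]
For the second, write
$\Lambda_t\le\int\1_{\{-\beta<R_r\le L+1\}}w_rJ_r\dd x+\1_{E_\beta^c}Q_r$, and put
$\mathcal W=W_\sigma(1)+e^{-2(r-\sigma)}Q_\sigma$. By Lemma~\ref{lem:SH} and
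$\E Q_\sigma\le C$, we have $\mathcal W=O(t^{-1/2})$ almost surely. Under the
tilt by $w$ and given $\F_\sigma$, the variable $R_r(x)$ has density at most
$Ct^{-3/10}$. Cauchy--Schwarz and \eqref{eq:J} therefore give
\[
 \E_\sigma\sqrt{\Lambda_t}\le C\sqrt{\mathcal W}
 \Bigl\{\bigl((L+1+\beta)t^{-3/10}\bigr)^{1/4}
 +\Prob_\sigma(E_\beta^c)^{1/2}\Bigr\}.
\]
On $E_\beta$ the expression in braces tends to zero, by L\'evy's zero--one law.
Thus $\E_\sigma S_t\le(\sqrt{d\mathsf v}+o(1))t^{1/4}$, and \eqref{eq:Bconc}
completes the proof.
\end{proof}

\subsection{The lower bound}
\begin{proposition}\label{prop:Blow}
For large $i$ let $t_i>s_i$ solve $t_i-8\log t_i=s_i$. Almost surely,
$\liminf_it_i^{-1/4}S_{t_i}\ge\sqrt{d\mathsf v}$.
\end{proposition}
\begin{proof}
Take $t=t_i$, so that $r=s_i$. By Lemma~\ref{lem:moments}(ii),
$\E[\Lambda_t;\tau_\beta>r]\le C_\beta t^{-7/5}$. Since
$\sum_it_i^{-9/20}<\infty$, this and \eqref{eq:Bhigh} show that almost surely
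\[
 \Lambda_t=o(t^{-1/2}),\qquad \max_{\A_t}|Z_n'|=o(t^{1/4}).
\]
By \eqref{eq:Bout} it remains to bound $\max_{\A_t}|Z_n|$ from below.

Let $I$ contain one point of each pair $\pm n$ in
$\A_t\cap\lceil\exp(2r^{9/10})\rceil\Z^d$. Then $\log\#I=(d+o(1))t$. The
functions $e^{-\gamma^2r}F^2$ and $\psi^2w_r$ differ by at most $C\Lambda_t$ in
$L^1$, and $Q_r=O(t)$ almost surely. By Lemmas~\ref{lem:cov} and \ref{lem:SH},
the variables $\operatorname{Re}G_n$, $n\in I$, have variances
$\frac12(\mathsf v+o(1))t^{-1/2}$ and covariances $o(t^{-1/2})$, uniformly.
The Sudakov--Fernique inequality, by comparison with independent variables,
gives
\[
 \E_r\max_I\operatorname{Re}G_n\ge(\sqrt{d\mathsf v}-o(1))t^{1/4}.
\]
Fix $0<\varepsilon<1/2$ and let
$\lambda=(1-2\varepsilon)\sqrt{d\kappa_*\,tW_r(\psi^2)}$. By Gaussian
concentration, $\Prob_r(\max_I|G_n|\le(1+\varepsilon)\lambda)\le e^{-c\varepsilon^2t}$
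for large $i$. Lemma~\ref{lem:interp} and \eqref{eq:Berr} now show that
$\Prob_r(\max_I|Z_n|\le\lambda)$ is almost surely summable in $i$. Apply the
conditional Borel--Cantelli lemma and let $\varepsilon\downarrow0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Consider the seminorms
\[
 \mathcal N_N(\psi)=(\log N)^{-1/4}\max_{|n|\le N}|n|^\delta|\wh{\psi\mu}(n)| .
\]
Since $t_{i+1}/t_i\to1$, Propositions~\ref{prop:Bup} and \ref{prop:Blow} give
$\mathcal N_N(\psi)\to\sqrt{d\kappa_*\nu(\psi^2)}$ almost surely. This holds on
one event for $\psi=1$ and a countable $C^{2d}$-dense set of strictly positive
smooth functions. By \eqref{eq:mult},
$\limsup_N\mathcal N_N(\psi)\le C\|\psi\|_{C^{2d}}\lim_N\mathcal N_N(1)$ for all
smooth $\psi$. The convergence therefore holds, on the same event, for every
strictly positive smooth function. Taking $\psi=f$ gives the limit
$\sqrt{dV}$, by Lemma~\ref{lem:coupling}. The limsup assertion follows from this
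limit.\qed

\section{The frozen integral classes}\label{sec:C}
Throughout this section $\gc/2<\gamma<\gc$.

\subsection{The convergent class}
\begin{proposition}\label{prop:tail}
For $\beta\ge1$, $T\ge4$ and $\lambda>0$,
\[
 \Prob\Bigl(E_\beta,\ \sup_{|n|\ge e^T}|n|^\delta|\wh\mu(n)|>\lambda\Bigr)
 \le C\beta\lambda^{-\alpha}T^{-1/2}.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:a} we can fix $p\ge2$ with $a-\frac12-\frac1p\ge\frac1{2\alpha}$.
Let $t$ range over the integers $t\ge T-1$, and let $S_t=S_t(1)$. Then
\[
 \Bigl(\sum_t\mm(t-s)^p\Bigr)^{2/p}\le
 \begin{cases}CT^{-1/\alpha},&s\le T/2,\\ C,&s>T/2.\end{cases}
\]
Consider the martingales $N_s^t=\E[S_t\mid\F_{s\wedge\tau_\beta}]-\E S_t$, with
counting measure in $t$. By Proposition~\ref{prop:conc} and Minkowski's
inequality, they satisfy the hypothesis of Lemma~\ref{lem:max} with
$A_s=C\int_0^{s\wedge\tau_\beta}(\sum_t\mm(t-v)^p)^{2/p}Q_v\dd v$. Here
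\[
 A_\infty\le CT^{-1/\alpha}\int_0^\infty Q_s\dd s
 +C\1_{\{\tau_\beta>T/2\}}\int_{T/2}^\infty Q_s\dd s .
\]
By \eqref{eq:tail} and Lemma~\ref{lem:moments}(i),
$\Prob(A_\infty>\lambda^2)\le C\beta\lambda^{-\alpha}T^{-1/2}$ for all
$\lambda>0$. Since $p>\alpha$, the same bound holds for
$\E\min\{1,(A_\infty/\lambda^2)^{p/2}\}$. Hence it holds for
$\Prob(E_\beta,\ \sup_t|S_t-\E S_t|>\lambda/2)$.

Finally, $\sup_t\E S_t\le C_1T^{-1/(2\alpha)}$ by \eqref{eq:first}. This proves
the claim for $\lambda\ge2C_1T^{-1/(2\alpha)}$. For smaller $\lambda$ it is
trivial after increasing $C$.
\end{proof}

Suppose that $\int_1^\infty\dd x/H(x)<\infty$. Apply the proposition with
$T=e^j$ and $\lambda=\varepsilon(H(j)e^{-j/2})^{1/\alpha}$, for rational
$\varepsilon>0$. Since $\sum_j1/H(j)<\infty$, almost surely
\[
 \sup_{|m|\ge\exp(e^j)}|m|^\delta|\wh\mu(m)|=o\bigl((H(j)e^{-j/2})^{1/\alpha}\bigr).
\]
For large $|n|$ take $j=\lfloor\log\log|n|\rfloor-1$. Then $|n|/2\ge\exp(e^j)$,
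$e^j\asymp\log|n|$ and $H(j)\le H(\log\log|n|)$. By \eqref{eq:mult} and
$M_\gamma=f\mu$,
\begin{equation}\label{eq:conv}
 \Omega_H(|n|)\,|C_n|\to0\qquad\text{almost surely}.
\end{equation}

\subsection{The divergent class}
\begin{proposition}\label{prop:div}
If $\int_1^\infty\dd x/H(x)=\infty$, then almost surely
\[
 \limsup_{N\to\infty}\Omega_H(N)\sup_x\mu(B(x,1/N))=\infty .
\]
\end{proposition}
\begin{proof}
It suffices to show that the limsup is positive. Indeed,
$H(x)(1+\int_1^x\dd y/H(y))$ is again a nondecreasing gauge with divergent
integral, and its ratio to $H$ tends to infinity.

Let $T_j=32^j$ and $H_j=H(\log T_{j+1})$. Then $\sum1/H_j=\infty$, and this
remains true if we keep only the large indices with $H_j\le j^2$. All sums
below run over these indices. Define $L_j\ge0$ by
$e^{\gc L_j}=\sqrt{T_j}/H_j$, and put
\[
 \sigma_j=\tau(T_j,L_j),\qquad \mathcal A_j=\{\sigma_j\le T_{j+1}\},\qquad
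 \Sigma_m=\sum_{j\le m}1/H_j .
\]
Since $\mathcal A_j\in\F_{T_{j+1}}$, Lemma~\ref{lem:hit} and L\'evy's form of
the Borel--Cantelli lemma give
\begin{equation}\label{eq:count}
 \liminf_m\Sigma_m^{-1}\sum_{j\le m}\1_{\mathcal A_j}>0\qquad\text{almost surely}.
\end{equation}
We show that few of these crossings fail to produce a heavy ball. Let
\[
 \mathcal A_j^\varepsilon=\mathcal A_j\cap\Bigl\{\sup_x\mu(B(x,e^{-\sigma_j}))
 <\varepsilon e^{-\delta\sigma_j-\gamma L_j}\Bigr\}.
\]
By \eqref{eq:energy} and Lemma~\ref{lem:moments}(ii),
\[
 \Prob(E_\beta,\ \sigma_j=T_j)
 \le Ce^{2\gamma L_j}\E[Q_{T_j};\tau_\beta>T_j]\le C_\beta T_j^{1/\alpha-7/5},
\]
which is summable. For $\varrho\ge1$, \eqref{eq:super} with $b=2\gamma-\gc$ and
Lemma~\ref{lem:moments}(i) give
\[
 \Prob(E_\beta,\ T_j<\sigma_j<\infty,\ Q_{\sigma_j}>\varrho^2e^{-2\gamma L_j})
 \le C_\beta\varrho^{-2}/H_j .
\]
Now suppose that $\sigma=\sigma_j<\infty$ and
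$Q_\sigma\le\varrho^2e^{-2\gamma L_j}$. The function
$e^{-\gamma R_\sigma}=e^{(\delta-d)\sigma}\mu_\sigma$ is at least
$e^{-\gamma L_j}$ at some $\F_\sigma$-measurable point $y$. By \eqref{eq:sob} and
\eqref{eq:energy}, its gradient is at most $C\varrho e^\sigma e^{-\gamma L_j}$.
It is therefore at least $\frac12e^{-\gamma L_j}$ on
$B(y,c_1e^{-\sigma}/\varrho)$, for a constant $c_1<1$. By the scaling property,
the conditional probability of $\mathcal A_j^\varepsilon$ given $\F_\sigma$ is
then at most $\Prob(\mu(B(0,c_1/\varrho))<2\varepsilon)$. Also
$\Prob(\tau_\beta>T_j,\ \sigma_j<\infty)\le C_\beta/H_j$ by \eqref{eq:cross}.
Combining these bounds with Fatou's lemma,
\[
 \E\Bigl[\1_{E_\beta}\liminf_m\Sigma_m^{-1}\sum_{j\le m}\1_{\mathcal A_j^\varepsilon}\Bigr]
 \le C_\beta\bigl\{\varrho^{-2}+\Prob(\mu(B(0,c_1/\varrho))<2\varepsilon)\bigr\}.
\]
Since $\mu$ has full support, the right side tends to zero when first
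$\varepsilon\downarrow0$ and then $\varrho\to\infty$. The liminf is monotone in
$\varepsilon$, so it tends to zero almost surely as $\varepsilon\downarrow0$.
By \eqref{eq:count}, there is almost surely an $\varepsilon>0$ for which
$\mathcal A_j\setminus\mathcal A_j^\varepsilon$ occurs infinitely often. On
that event, $N=e^{\sigma_j}$ satisfies $T_j\le\log N\le T_{j+1}$, and so
\[
 \sup_x\mu(B(x,1/N))\ge\varepsilon N^{-\delta}(H_j/\sqrt{T_j})^{1/\alpha}
 \ge\varepsilon/\Omega_H(N).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
A product of Fej\'er kernels of order $\lfloor N/\sqrt d\rfloor$ is
nonnegative and at least $cN^d$ on $B(0,1/N)$. Hence
\[
 \sup_xM_\gamma(B(x,1/N))\le CN^{-d}\sum_{|n|\le N}|C_n| .
\]
Since $\delta<d$ and $H$ is nondecreasing, $N^{-d}\Omega_H(N)\to0$ and
$\sum_{16\le|n|\le N}\Omega_H(|n|)^{-1}\le CN^d/\Omega_H(N)$. Therefore
\[
 \limsup_{N\to\infty}\Omega_H(N)\sup_xM_\gamma(B(x,1/N))
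 \le C\limsup_{|n|\to\infty}\Omega_H(|n|)\,|C_n| .
\]
In the convergent case both sides vanish by \eqref{eq:conv}. In the divergent
case both are infinite by Proposition~\ref{prop:div}, because
$M_\gamma\ge(\min f)\mu$.\qed

\appendix
\section{The killed critical mass}\label{app:killed}
Let $\Pi_v(z)$ be the probability that Brownian motion started at $z$ stays
positive up to time $v$. It vanishes for $z\le0$, and
$\Pi_v'(z)=\sqrt{2/(\pi v)}\,e^{-z^2/(2v)}$ for $z>0$. Fix $T\ge0$, $U\ge T+2$
and $L\ge0$. Put $\tau_x=\inf\{s\ge T:R_s(x)\le L\}$ and
\[
 w^\dagger(x)=\1_{\{\tau_x>U\}}w_U(x),\quad
 \overline w=w_T\Pi_{U-T}(R_T-L),\quad
 \mathcal K=\int\1_{\{\tau_x\le U\}}w_{\tau_x}(x)\dd x .
\]

\begin{lemma}\label{lem:killed}
We have $\E_T\mathcal K=W_T(1)-\int\overline w\dd x$ and
$\operatorname{Var}(\mathcal K\mid\F_T)\le Ce^{-\gc L}W_T(1)$. For bounded
deterministic $\psi$,
\[
 \E\max_{|l|\le e^{2U}}|\wh{\psi w^\dagger}(l)-\wh{\psi\overline w}(l)|
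 \le C\|\psi\|_\infty\sqrt U\,e^{-\gc L/2}.
\]
\end{lemma}
\begin{proof}
For $T\le s<U$, tilting gives
$\E_sw^\dagger(x)=\1_{\{\tau_x>s\}}w_s\Pi_{U-s}(R_s-L)$. This martingale and
$w_{s\wedge\tau_x}(x)$ are stochastic integrals against $X(x)$. Their integrands
are bounded by $C\1_{\{\tau_x>s\}}w_s(1+\Pi_{U-s}'(R_s-L))$. Integrate either
one in $x$ against a function of modulus at most one. By Young's inequality
and $e^{-sd}w_s=e^{-\gc R_s}$, the resulting bracket is at most $CA_s$, where
\[
 A_s=\int_T^s\!\!\int\1_{\{\tau_x>v\}}w_ve^{-\gc R_v}
 \bigl(1+\Pi_{U-v}'(R_v-L)^2\bigr)\dd x\dd v .
\]
Under the tilt, $z=R_v(x)-L$ is a Brownian motion, here killed at zero. Its
Green function is at most $2z$, and $\Pi'_{U-v}\le1$ for $v\le U-1$. For
$v>U-1$ its density is at most $Cz$, and
$\int_0^\infty z\Pi_{U-v}'(z)^2\dd z=1/\pi$. Hence
$\E_TA_U\le Ce^{-\gc L}W_T(1)$. Since
$\mathcal K=\int(w_{U\wedge\tau_x}-w^\dagger)\dd x$, the assertions on
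$\mathcal K$ follow. The last assertion follows from Lemma~\ref{lem:max}.
\end{proof}

\subsection*{Proof of Lemma~\ref{lem:SH}}
Take $T=U^{9/10}$ and $L=\log^2U$. Tilt and apply the Markov property at time
$T$. Since $\Pi_v$ is Lipschitz with constant $v^{-1/2}$,
\[
 \sqrt U\,\E[\|w_U-w^\dagger\|_1;E_\beta]
 \le C\sqrt U\,\frac{\beta}{\sqrt T}\,\frac{L+\beta}{\sqrt{U-T}}
 \le C_\beta U^{-9/20}\log^2U .
\]
This is summable along $U=i^{5/2}$. By Lemma~\ref{lem:killed}, it follows that
almost surely
\[
 \max_{|l|\le e^{2U}}\sqrt U\,|\wh{\psi w_U}(l)-\wh{\psi\overline w}(l)|\to0 .
\]
The function $\psi\overline w$ is Lipschitz, with
$\|\nabla(\psi\overline w)\|_1\le Ce^TQ_T^{(0)}$. Thus
$\E\sup_{|l|\ge e^{2T}}|\wh{\psi\overline w}(l)|\le Ce^{-T}$, which proves the
second assertion.

For the first, work on $E_\beta$. Uniformly where $R_T\le U^{0.48}$,
\[
 \sqrt U\,\Pi_{U-T}(R_T-L)=(\sqrt{2/\pi}+o(1))(R_T+\beta)+O(L).
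\]
We have $LW_T(1)\to0$ by Lemma~\ref{lem:moments}(i). Since $\sqrt T=U^{0.45}$,
the mean of $\int w_T(\sqrt U+R_T)\1_{\{R_T>U^{0.48}\}}\dd x$ decays faster than
every power of $U$. Theorem~\ref{thm:import}(ii) now gives
$\sqrt U\int\psi\overline w\dd x\to\sqrt{2/\pi}\,D(\psi)$.\qed

\subsection*{Proof of Lemma~\ref{lem:hit}}
Take $T=T_j=s_{4^j}$, $U=32T$ and $L=L_j$. By Lemma~\ref{lem:SH},
$\sqrt T\,W_T(1)\to\sqrt{2/\pi}\,D(1)>0$. On $E_\beta$,
\[
 \int\overline w\dd x\le\sqrt{\frac{2}{31\pi T}}\int(R_T+\beta)w_T\dd x
 =(31^{-1/2}+o(1))W_T(1).
\]
Hence $W_T(1)/2\le\E_T\mathcal K\le W_T(1)$ for large $j$. If $\mathcal K>0$,
then $\tau(T,L)\le U$. By Cauchy--Schwarz and Lemma~\ref{lem:killed},
\[
 \Prob_T(\mathcal K>0)\ge\frac{(\E_T\mathcal K)^2}{\E_T\mathcal K^2}
 \ge c\min\{1,e^{\gc L}W_T(1)\},
\]
which proves the lemma.\qed

\section{Gaussian interpolation}\label{app:interp}
\subsection*{Proof of Lemma~\ref{lem:interp}}
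We work conditionally on $\F_r$. Tile $\T^d$ by congruent cubes $U_i$ of side
in $[e^{-r},2e^{-r}]$. Let $Y_i\in\mathbb C^I$ be the contribution of $U_i$ to
the vector $Y=(Z_n/\lambda_n)_{n\in I}$. These vectors are centered. Two
families of them are independent if no cube of one touches a cube of the
other. Since $\|\mu_{r,u}(x)\|_{L^3(\Prob)}=e^{\gamma^2(u-r)}$ and
$\delta+\gamma^2\le d$, Minkowski's inequality gives
\begin{equation}\label{eq:third}
 \sum_i\E_r\|Y_i\|_\infty^3
 \le C\lambda^{-3}e^{3d(u-r)}\sum_i\Bigl(e^{\delta r}\int_{U_i}|F|\dd x\Bigr)^3
 \le C\lambda^{-3}\Theta .
\end{equation}

Choose an even integer $p\ge4$ with $(\#I)^{1/p}\le1+\varepsilon/2$ and
$p\le Cu/\varepsilon$. Let $\Phi(z)=\chi(\|z\|_p)$, where $\chi$ rises smoothly
from $0$ to $1$ on $[1+\varepsilon/2,1+\varepsilon]$ and has $j$th derivative
bounded by $C\varepsilon^{-j}$ for $j\le3$. Then
\[
 \1_{\{\|z\|_\infty>1+\varepsilon\}}\le\Phi(z)\le\1_{\{\|z\|_\infty>1\}} .
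\]
Where $1\le\|z\|_p\le2$, H\"older's inequality bounds the $j$th derivative of
$\|z\|_p$ by $Cp^{j-1}$, for $j\le3$, as a multilinear form on $\ell^p$. Since
$\|\cdot\|_p\le2\|\cdot\|_\infty$, the third derivative of $\Phi$ has norm at
most $Cu^2\varepsilon^{-3}$ as a form on $\ell^\infty$.

Let $\widetilde G=(G_n/\lambda_n)$ be independent of $Y$, and put
$Y^\theta=\sqrt\theta\,Y+\sqrt{1-\theta}\,\widetilde G$. Let $Y_i'$ be the sum
of the $Y_j$ over cubes that equal or touch $U_i$. Let $Y_i''$ be the sum over
cubes that equal or touch one of those. Gaussian integration by parts gives
\[
 \frac{\mathrm d}{\mathrm d\theta}\E_r\Phi(Y^\theta)
 =\frac12\sum_i\Bigl\{\theta^{-1/2}\E_r\Phi'(Y^\theta)[Y_i]
 -\E_r\Phi''(Y^\theta)\cdot\E_r[Y_i\otimes Y_i']\Bigr\}.
\]
Expand $\Phi'$ around $Y^\theta-\sqrt\theta\,Y_i'$, which is independent of the
centered vector $Y_i$. Then move the argument of $\Phi''$, in both terms, to
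$Y^\theta-\sqrt\theta\,Y_i''$, which is independent of $(Y_i,Y_i')$. The main
terms cancel. The remainder is at most
$Cu^2\varepsilon^{-3}\sum_j\E_r\|Y_j\|_\infty^3$, where $j$ ranges over the at
most $5^d$ cubes occurring in $Y_i''$. By \eqref{eq:third},
\[
 |\E_r\Phi(Y)-\E_r\Phi(\widetilde G)|\le Cu^2(\varepsilon\lambda)^{-3}\Theta,
\]
and both inequalities follow.\qed

\end{document}
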